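\documentclass[a4paper]{amsart}
\usepackage[textwidth=15cm,top=3cm,bottom=3cm,hcentering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{IA}{Theorem \ref{lift}}
\newtheorem*{IB}{Theorem \ref{main}}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathsf{G}}
\newcommand{\TT}{\mathsf{T}}
\newcommand{\Aff}{\mathbb{A}^1}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Vv}{\mathcal{V}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Mpre}{\mathfrak{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tw}[1]{\langle #1\rangle}
\newcommand{\Map}{\mathrm{Map}}
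\newcommand{\Hom}{\underline{\mathrm{Hom}}}
\newcommand{\Corr}{\mathrm{Corr}}
\newcommand{\Log}{\mathrm{Log}}
\newcommand{\rat}{\mathrm{rat}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\CBM}{C^{\mathrm{BM}}}
\newcommand{\ov}{\overline}
\newcommand{\lra}{\longrightarrow}

\title[Formality of Gromov--Witten theory]{Formality of the Gromov--Witten theory\\ of projective manifolds in all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Gromov--Witten classes of a projective manifold form a cohomological field theory. We lift it, in all genera, to a homotopy coherent action of the chains on the moduli spaces of stable curves, and we show that this action lives in complexes of mixed Hodge structures. Purity of weights then implies that it is formal over the rational numbers. This is the mirror counterpart, extended to every genus and every projective manifold, of the formality theorem of Cirici and Horel for the Barannikov--Kontsevich algebra of a Calabi--Yau manifold.
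\end{abstract}

\maketitle

\section{Introduction}

Kontsevich and Manin \cite{KM} organized the Gromov--Witten classes of a projective manifold $X$ into a \textit{cohomological field theory}: an action on $H^*(X)$ of the homology of the moduli spaces $\Mbar_{g,n}$, compatible with the gluing of curves. Its genus zero part is a hypercommutative algebra, which mirror symmetry compares with the one attached by Barannikov and Kontsevich \cite{BK} to a Calabi--Yau manifold. Behrend and Manin \cite{BM}, \cite{Be} constructed this action algebraically, in the category of Chow motives.

On both sides of the mirror, the operations on cohomology are the shadow of finer operations on cochains. For Gromov--Witten theory, the relevant notion of field theory up to homotopy was studied by Dotsenko, Shadrin, Vaintrob and Vallette \cite{DSVV}. Following To\"en \cite{To}, Mann and Robalo \cite{MR} lifted the genus zero theory to derived categories, and Hirschi and Hugtenburg \cite{HH} recently constructed a chain-level theory for closed symplectic manifolds. For the Barannikov--Kontsevich algebra, Drummond-Cole and Vallette \cite{DCV} asked whether the finer structure contains anything that cohomology does not see. Cirici and Horel \cite{CH2} proved that it does not: the algebra is formal. Their theorem concerns genus zero and one side of the mirror. Here we treat the other side, in all genera and with no condition on the canonical class.

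\medskip

The guiding idea goes back to \cite{DGMS}: higher operations lower the degree and preserve the weight, so they must vanish when weight and degree agree. It was applied to the operad $\Mbar$ itself in \cite{GNPR}, and made functorial in \cite{CH1}. To apply it to Gromov--Witten theory, one needs the gluing axioms to hold, with all their higher homotopies, in a category that has weights. There are two difficulties. Spaces of stable maps are singular, and their virtual classes are usually defined only as homology classes. Moreover, stabilizing curves does not commute with passing to the boundary, so the splitting axiom does not come from a cartesian square. It is an identity of cycles.

We deal with both by working with sheaves. The virtual pullback of Khan \cite{Kh} and the flat pullback along the stabilization map can be cut into steps of two kinds. Steps of the first kind are formal consequences of the six operations. Those of the second kind are maps of sheaves which lie in \textit{discrete} mapping spaces: they are given by locally constant functions on Milnor fibres, or by cycles of top dimension. For such maps, an identity in cohomology already provides all higher homotopies. A related coherence problem, for Gysin maps of schemes, is studied in \cite{DFJ}. We obtain the following results.

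\subsection*{I. A lift to Hodge complexes}
Let $\Lambda$ be the Novikov ring of $X$. Homotopy cohomological field theories are defined in Section \ref{secOp}.

\begin{IA}
For any projective manifold $X$ there is a canonical homotopy cohomological field theory $\Omega_X$ over $\Lambda$, with values in complexes of rational mixed Hodge structures, whose cohomology is the Gromov--Witten theory of $X$ in all genera.
\end{IA}

The construction involves no perturbation or choice of charts, and the Hodge structures are only carried along by the operations. We call the underlying structure on complexes of $\QQ$-vector spaces the \textit{chain-level Gromov--Witten theory} of $X$.

\subsection*{II. Formality}
Our main result is:

\begin{IB}
There is an equivalence of modular operads $\theta:C_*(\Mbar;\QQ)\simeq H_*(\Mbar;\QQ)$, independent of $X$, with respect to which the chain-level Gromov--Witten theory of every projective manifold $X$ is formal.
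\end{IB}

\subsection*{III. Invariance}
The Gromov--Witten classes therefore determine all the higher operations. It follows that any other lift of these classes to Hodge complexes gives the same chain-level theory (Corollary \ref{unique}). It also follows that the chain-level theory, although built from algebraic geometry, depends only on the underlying symplectic manifold (Corollary \ref{sympl}).

\medskip

We should say what is not proved. We do not treat non-projective K\"ahler manifolds, and we do not compare $\Omega_X$ with the symplectic construction of \cite{HH}. Our field theories encode gluing and relabelling, but not the maps which forget a marked point.

Section \ref{secOp} contains the operadic definitions and the coherence lemmas. Section \ref{secHodge} recalls what we need about Hodge modules and derives a formality criterion. The geometry, together with the proofs of the theorems above, is in Section \ref{secGW}.

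\section{From modular operads to homotopy field theories}\label{secOp}

We use the language of \cite{HA}. ``Monoidal'' always means symmetric monoidal.

\subsection{Graphs and actions}
Following \cite{GK} and \cite{Co}, let $\GG$ be the following category. An object $A$ is a finite set of vertices $v$, each with a genus $g_v$ and a finite set of legs $F_v$, such that $2g_v-2+|F_v|>0$. Write
\[F(A)=\bigsqcup F_v,\qquad \chi(A)=\sum(1-g_v).\]
A morphism $u:A\to B$ is a graph, obtained by joining some legs of $A$ in pairs to form a set of edges $E(u)$, together with an identification of $B$ with the result of contracting each connected component to a vertex of the same total genus. Then
\begin{equation}\label{count}
|F(A)|-|F(B)|=2|E(u)|\quad\text{ and }\quad\chi(A)-\chi(B)=|E(u)|.
\end{equation}
Disjoint union makes $\GG$ monoidal, and a \textit{modular operad} is a monoidal functor out of $\GG$. The main example is $\Mbar_A=\prod_v\Mbar_{g_v,F_v}$.

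Let $\TT$ be the twisted arrow category of $\GG$. Its objects are the morphisms $\gamma:A\to A'$. A morphism from $\gamma$ to $\delta:B\to B'$ is a factorization
\begin{equation}\label{fact}
\gamma:\quad A\xrightarrow{\ u\ }B\xrightarrow{\ \delta\ }B'\xrightarrow{\ v\ }A'.
\end{equation}
The assignment $\gamma\mapsto(A,A')$ is a monoidal functor $\TT\to\GG\times\GG^{\op}$.

\begin{defi}\label{action}
Let $P$ be a modular operad in a monoidal $\infty$-category $\mathcal{C}$. Let $W:\GG^{\op}\to\mathcal{C}$ be a monoidal functor and $\Lambda$ a commutative algebra in $\mathcal{C}$. An \textit{action} of $P$ on $W$ over $\Lambda$ is a monoidal natural transformation of functors on $\TT$
\[\Omega_\gamma:P(A)\otimes W(A')\lra\Lambda,\qquad \gamma:A\to A'.\]
When $P$ is the operad of chains on $\Mbar$, we call $(W,\Lambda,\Omega)$ a \textit{homotopy cohomological field theory}.
\end{defi}

This is the adjoint form of a map of modular operads from $P$ to an endomorphism operad. In our example $W(A)$ is a shift of $C_*(X)^{\otimes F(A)}$, and a graph acts on $W$ by inserting the diagonal of $X$ along each edge. In an ordinary category, $\Omega$ is determined by its values on the identities of one-vertex objects. Naturality for the two morphisms $\mathrm{id}_A\leftarrow\gamma\to\mathrm{id}_{A'}$ is then the splitting axiom of \cite{KM}. In an $\infty$-category, the definition includes all the higher homotopies.

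\subsection{Coherence lemmas}
Let $\Vv=\mathrm{Ind}(\Vv^c)$, with $\Vv^c$ a small stable monoidal $\infty$-category whose tensor product is exact. Let $I$ be an ordinary monoidal category. A \textit{family} is a lax monoidal functor $\Dd$ from $I$ to presentable $\Vv$-linear $\infty$-categories. Each morphism $\varphi:i_1\otimes\cdots\otimes i_r\to j$, with $r\geq0$, gives a functor
\[\varphi:\Dd(i_1)\times\cdots\times\Dd(i_r)\lra\Dd(j).\]
The family corresponds to a cocartesian fibration of $\infty$-operads $\int\Dd\to I^\otimes$. A \textit{section} $b$ is an operadic section of this fibration. It consists of objects $b_i\in\Dd(i)$ and coherent maps $\varphi(b)\to b_j$, where $\varphi(b)$ stands for $\varphi(b_{i_1},\dots,b_{i_r})$. A \textit{cosection} $a$ is a section for the opposite categories $\Dd(i)^{\op}$, so that its structure maps are $a_j\to\varphi(a)$. A monoidal natural transformation of families carries sections to sections and cosections to cosections.

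\begin{lemm}\label{discrete}
Let $\Dd$ be a family.
\begin{enumerate}[(i)]
\item Suppose given objects $b_i$ and homotopy classes $\varphi(b)\to b_j$ which form a section at the level of homotopy categories. If all the spaces $\Map(\varphi(b),b_j)$ are discrete, these data lift to a section, uniquely up to a contractible choice.
\item Let $b$ and $b'$ be sections such that all the spaces $\Map(\varphi(b),b'_j)$ are discrete. Then any collection of homotopy classes $b_i\to b'_i$ commuting with the structure maps lifts uniquely to a morphism of sections.
\end{enumerate}
The dual statements hold for cosections.
\end{lemm}

\begin{proof}
The space of operations in $\int\Dd$ lying over $\varphi$, with inputs $b_{i_k}$ and output $b_j$, is $\Map(\varphi(b),b_j)$. In (i), the given objects and components form a suboperad of $\int\Dd$. The components are contractible, so this suboperad maps to $I^\otimes$ by an equivalence. In (ii), the space of morphisms $b\to b'$ is a limit, over the twisted arrow category of $I^\otimes$, of products of the spaces $\Map(\varphi(b),b'_j)$. A limit of discrete spaces is the set of compatible collections.
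\end{proof}

A \textit{system} is a triple $(\Dd,a,b)$ made of a family, a cosection and a section. A \textit{morphism} $(\Dd,a,b)\to(\Dd',a',b')$ is a monoidal natural transformation $\Phi:\Dd\to\Dd'$ together with morphisms $a'\to\Phi a$ and $\Phi b\to b'$. Define $\Hom(a_i,b_i)\in\Vv$ by
\[\Map(K,\Hom(a_i,b_i))=\Map(K\otimes a_i,b_i).\]

\begin{lemm}\label{hom}
A system defines a lax monoidal functor $\Hom(a,b):I\to\Vv$. A morphism of systems defines a monoidal natural transformation between these functors.
\end{lemm}

\begin{proof}
Mapping spaces are classified by the left fibration $\mathrm{Tw}(\mathcal{E})\to\mathcal{E}^{\op}\times\mathcal{E}$, which is natural in $\mathcal{E}$ and compatible with products. Applying it to $\Dd$ gives a left fibration of $\infty$-operads
\[\textstyle\int\mathrm{Tw}(\Dd)\lra\int\Dd^{\op}\times_{I^\otimes}\int\Dd.\]
Its pullback along $(a,b)$ classifies a lax monoidal functor $i\mapsto\Map(a_i,b_i)$, naturally in the system. Now replace $I$ by $(\Vv^c)^{\op}\times I$ and $a$ by $(K,i)\mapsto K\otimes a_i$. We obtain a lax monoidal functor from $I$ to presheaves on $\Vv^c$ with the Day convolution. Its values are left exact presheaves, that is, objects of $\Vv$.
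\end{proof}

We also use the following case of \cite[Corollary 7.3.2.7]{HA}.

\begin{lemm}\label{adjoint}
Let $\Phi:\Dd\to\Dd'$ be a monoidal natural transformation of families, with objectwise right adjoints $\Phi^R$. For any section $b'$ of $\Dd'$, the objects $\Phi^Rb'_i$ form a section of $\Dd$, and the counits form a morphism of sections $\Phi\Phi^Rb'\to b'$.
\end{lemm}

\section{Hodge modules and formality}\label{secHodge}

\subsection{Hodge modules on stacks}
Stacks are algebraic and locally of finite type over $\CC$. A derived stack is replaced by its classical truncation whenever we take sheaves on it. Proper maps are assumed to be representable by Deligne--Mumford stacks.

From now on $\Vv^c$ is the bounded derived $\infty$-category of graded-polarizable rational mixed Hodge structures. We write $K\tw{k}=K(k)[2k]$, and $\rat$ for the functor which forgets the Hodge structure.

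Building on \cite{Sa} and \cite{LZ}, Tubach \cite{Tu} attaches to each stack $Y$ a presentable $\infty$-category $D(Y)$ of mixed Hodge modules, with $D(\mathrm{pt})=\Vv$. Denote its unit by $\one$ and its dualizing object by $\omega_Y$. We use these properties.
\begin{enumerate}[(H1)]
\item $D$ is a lax monoidal functor on the $\infty$-category $\Corr$ of correspondences of stacks. It sends $Y\xleftarrow{p}T\xrightarrow{q}Y'$ to $q_!p^*$.
\item If $p$ is smooth of relative dimension $d$, then $p^!\simeq p^*\tw{d}$. If $q$ is proper, then $q_!\simeq q_*$. If $\rho$ is a vector bundle stack, then $\rho^*$ is fully faithful.
\item There is a standard t-structure, detected on smooth charts, with $\one$ in its heart. Constructible objects satisfy Verdier biduality. On them, the functor $\rat$ to ordinary sheaves is t-exact, conservative, and commutes with the operations.
\end{enumerate}
By (H3), if $K$ is constructible and lies in degrees $\geq0$, then $\Map(\one,K)$ is discrete and injects into $H^0(Y(\CC),\rat\,K)$. Equalities in such a space can be checked topologically.

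\subsection{Borel--Moore chains}
A \textit{diagram} on $I$ is a lax monoidal functor $Y:I\to\Corr$. It assigns to each $\varphi$ a correspondence
\[Y_{i_1}\times\cdots\times Y_{i_r}\xleftarrow{\ p\ }Y_\varphi\xrightarrow{\ q\ }Y_j,\]
and it defines a family $D(Y)$. We only consider diagrams whose \textit{forward} maps $q$ are proper. If the \textit{backward} maps $p$ are smooth, a \textit{grading} is a collection of locally constant integer functions $k_i$ on the $Y_i$ such that
\[q^*k_j=p^*(k_{i_1}+\cdots+k_{i_r})+\dim p.\]

Consider a map of diagrams $\eta:Y\to Y'$, that is, a compatible collection of maps on all the stacks $Y_i$ and $Y_\varphi$. If the squares which $\eta$ forms with the forward maps are cartesian, then $\eta$ read backwards is a monoidal natural transformation in $\Corr$. So $\eta^*$ is a transformation of families. In the same way, $\eta_!$ is a transformation of families if the squares formed with the backward maps are cartesian.

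\begin{prop}\label{BM}
For any diagram $Y$, the objects $\one$ form a canonical cosection of $D(Y)$. If $k$ is a grading, the objects $\omega_Y\tw{-k}$ form a canonical section. Hence the Borel--Moore chains
\[\CBM(Y)\tw{-k}:=\Hom(\one,\omega_Y\tw{-k})\]
form a lax monoidal functor $I\to\Vv$.
\end{prop}

\begin{proof}
We have $\varphi(\one)=q_*\one$. By (H2) and the K\"unneth isomorphism, we also have
\[\varphi(\omega\tw{-k})=q_!\,\omega_{Y_\varphi}\tw{-k_j}.\]
Take as structure maps the unit $\one\to q_*\one$ and the counit $q_!\omega\to\omega$. By adjunction and biduality, both lie in a mapping space equivalent to the discrete space $H^0(Y_\varphi,\QQ)$, and both correspond to the constant function $1$. They are compatible with composition, because Poincar\'e duality is transitive and commutes with base change. Permutations introduce no sign, since all shifts are even. Now apply Lemmas \ref{discrete} and \ref{hom}.
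\end{proof}

For $I=\GG$, $Y=\Mbar$ and $k=0$, this gives the modular operad $P$ of chains on $\Mbar$, with its Hodge structure.

\subsection{Specialization}
Let $Y\to\Aff$ be a stack with open part $j:S\times\Gm\to Y$ over $\Gm$ and zero fibre $i:N\to Y$. Let $\Log$ be the logarithm sheaf on $\Gm$, the colimit of the symmetric powers of the Kummer extension of $\QQ(-1)$ by $\QQ$. It is a commutative algebra, and it sits in an exact sequence $0\to\one\to\Log\to\Log(-1)\to0$. For $K\in D(S)$ put
\[\Psi(K):=i^*j_*(K\boxtimes\Log).\]
If $K$ is constructible then so is $\Psi(K)$, and $\rat\,\Psi(K)$ is the unipotent part of the complex of nearby cycles (see \cite{Bei}, \cite{Sa}, \cite{Tu}). The connecting map $\Log\to\one(1)[1]$ and the localization triangle give a map
\[\mathrm{sp}:\Psi(\omega_S)\lra i^*j_*\,\omega_{S\times\Gm}[-1]\lra\omega_N.\]
We fix its sign so that it is the identity for $Y=\Aff$. On global sections it induces the usual specialization $H^{\mathrm{BM}}_*(S)\to H^{\mathrm{BM}}_*(N)$.

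The following local description is classical. On a smooth chart, the costalks of $\Psi(\omega_S)$ are the unipotent parts of the homology of the Milnor fibres, and $\mathrm{sp}$ is the degree map on $H_0$. Dually, the Verdier dual $\mathbb{D}\Psi(\omega_S)\simeq\Psi(\one)$ lies in degrees $\geq0$. Sections of its $H^0$ are locally constant functions on Milnor fibres, and $\mathrm{sp}$ corresponds to the function $1$.

\subsection{A formality criterion}
Call $K\in\Vv^c$ \textit{pure} if $H^n(K)$ is pure of weight $n$ for all $n$. Pure objects are stable under tensor products and under $\tw{k}$. We view graded vector spaces as complexes with zero differential. The next statement is due to Cirici and Horel \cite{CH1}, and we recall its proof.

\begin{prop}\label{purity}
On pure objects there is an equivalence of monoidal $\infty$-functors $\theta:\rat\simeq H^*$ which induces the identity in cohomology.
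\end{prop}

\begin{proof}
The weight filtration of rational mixed Hodge structures has a functorial splitting over $\QQ$, compatible with tensor products \cite[Section 4]{CH1}. So $\rat$ factors, as a monoidal functor, through complexes of weight-graded vector spaces. A pure object goes to a complex whose part of weight $n$ has cohomology only in degree $n$. Mapping spaces between such complexes are discrete, so $H^*$ identifies their $\infty$-category with that of graded vector spaces. Under this identification, forgetting the weight becomes the inclusion of complexes with zero differential.
\end{proof}

We fix $\theta$ once and for all. The stacks $\Mbar_A$ are smooth and proper, so $P$ is pure, and we obtain $\theta:C_*(\Mbar;\QQ)\simeq H_*(\Mbar;\QQ)$.

\begin{defi}
A homotopy cohomological field theory $(W,\Lambda,\Omega)$ in complexes of $\QQ$-vector spaces is \textit{formal} if it is equivalent to the theory $(H^*W,H^*\Lambda,H^*\Omega)$, on which $C_*(\Mbar;\QQ)$ acts through $\theta$.
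\end{defi}

Novikov rings are complete, so we allow $\Lambda$ to be a tower of commutative algebras $\Lambda_d$. An action over $\Lambda$ then means a compatible system of actions over the $\Lambda_d$. After applying $\rat$, this is the same as an action over the limit of the tower.

\begin{prop}\label{criterion}
Let $(W,\Lambda,\Omega)$ be a homotopy cohomological field theory in $\Vv$. If all the objects $W(A)$ and $\Lambda_d$ are pure, then $\rat(W,\Lambda,\Omega)$ is formal.
\end{prop}

\begin{proof}
The functors $P$ and $W$, the tower $\Lambda$ and the transformation $\Omega$ all lie in the full monoidal subcategory of pure objects. Apply the equivalence of Proposition \ref{purity} to all of them at once. Its component on $P$ is the fixed equivalence $\theta$.
\end{proof}

\section{Homotopy field theories of projective manifolds}\label{secGW}

Let $X$ be a connected projective manifold of dimension $m$. Let $\mathsf{B}\subset H_2(X;\mathbb{Z})$ be the monoid of effective classes, including $0$. Write $c_1(\beta)$ for the degree of $T_X$ on $\beta$, and put
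\[k(A):=m\,(|F(A)|-\chi(A)).\]
By \eqref{count}, for $v:B'\to A'$ we have $k(B')=k(A')+m|E(v)|$.

\subsection{The moduli diagrams}
The stacks $X^{F(A)}$ form a diagram on $\GG^{\op}$. A graph $v:B'\to A'$ gives the correspondence
\[X^{F(A')}\longleftarrow X^{F(A')}\times X^{E(v)}\lra X^{F(B')}\]
made of a projection and a product of diagonals. The function $k$ is a grading. We set
\[W_X(A):=\CBM(X^{F(A)})\tw{-k(A)}\simeq C^*(X)^{\otimes F(A)}\tw{m\chi(A)}.\]
By the K\"unneth formula, this is a monoidal functor with pure values.

Let $\Mpre_A=\prod_v\Mpre_{g_v,F_v}$ be the smooth stack of prestable curves. Its gluing maps are finite. For $\gamma:A\to A'$ put
\[\ov S_\gamma:=\Mbar_A\times X^{F(A')}\quad\text{ and }\quad S_\gamma:=\Mpre_A\times X^{F(A')}.\]
These are diagrams on $\TT$, graded by $k(A')$. To the morphism $\varphi$ in \eqref{fact} corresponds
\[S_\gamma\longleftarrow S_\varphi:=\Mpre_A\times X^{F(A')}\times X^{E(v)}\lra S_\delta,\]
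and similarly for $\ov S$. The diagram $\ov S$ is pulled back from $\GG\times\GG^{\op}$, and there its Borel--Moore chains are monoidal by the K\"unneth formula. A monoidal functor on a product is the tensor product of its restrictions to the factors, so
\begin{equation}\label{source}
\CBM(\ov S_\gamma)\tw{-k}\simeq P(A)\otimes W_X(A')
\end{equation}
as monoidal functors on $\TT$.

Let $C_\gamma\to\Mpre_A$ be the universal curve glued along $E(\gamma)$. Its marked points are indexed by $F(A')$ and its connected components by the vertices of $A'$. Let $M_\gamma$ be the open substack of stable maps, of all degrees, in the derived stack of maps $h:C_\gamma\to X$ over $\Mpre_A$ (see \cite{STV}). Evaluation gives a representable map $f_\gamma:M_\gamma\to S_\gamma$, with relative tangent complex
\[R\Gamma\Big(C_\gamma,\,h^*T_X\big(-\textstyle\sum_{l\in F(A')}x_l\big)\Big).\]
So $f_\gamma$ is quasi-smooth. By Riemann--Roch, its virtual relative dimension in total degree $\beta$ is
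\begin{equation}\label{rank}
r=c_1(\beta)-k(A').
\end{equation}

For $\varphi$ as in \eqref{fact}, evaluation at the nodes indexed by $E(v)$ lifts $f_\gamma$ to a map $M_\gamma\to S_\varphi$.

\begin{lemm}\label{cartesian}
We have $M_\gamma\simeq M_\delta\times_{S_\delta}S_\varphi$ as derived stacks. The correspondences of arrows
\[(M_\gamma\to S_\gamma)\longleftarrow(M_\gamma\to S_\varphi)\lra(M_\delta\to S_\delta)\]
define a monoidal functor from $\TT$ to correspondences in the $\infty$-category of arrows of derived stacks.
\end{lemm}

\begin{proof}
The pullback of $C_\delta$ to $\Mpre_A$ is $C_{\delta u}$. The curve $C_\gamma$ is the pushout of $C_{\delta u}$ which identifies the two marked points of each edge of $v$. Mapping into $X$ turns this pushout into a fibre product over the diagonals. Stability is a condition on the irreducible components, so it is unaffected. This proves the first claim.

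The three arrows depend functorially on the factorization \eqref{fact}, through gluing maps, diagonals and projections. They send disjoint unions to products. For a second morphism $\psi$ with source $\delta$ we have $S_\varphi\times_{S_\delta}S_\psi=S_{\psi\varphi}$, and the corresponding fibre product of sources is $M_\gamma\times_{M_\delta}M_\delta=M_\gamma$. So the correspondences compose as required.
\end{proof}

In particular $M$ is a diagram whose backward maps are identities. It is graded by $c_1(\beta)$.

\subsection{Stabilization}
Stabilization of curves commutes with gluing, since all vertices are of stable type. It therefore gives a map of diagrams $\pi:S\to\ov S$. This map is flat of relative dimension zero \cite{Be}.

\begin{prop}\label{stab}
Flat pullback along $\pi$ lifts to a monoidal natural transformation of functors on $\TT$
\[\pi^*:\CBM(\ov S)\tw{-k}\lra\CBM(S)\tw{-k}.\]
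\end{prop}

\begin{proof}
The squares that $\pi$ forms with the backward maps are cartesian, so $\pi_!$ is a transformation of families. We construct two morphisms of systems
\[(D(\ov S),\one,\omega\tw{-k})\lra(D(\ov S),\pi_!\one,\omega\tw{-k})\longleftarrow(D(S),\one,\omega\tw{-k}).\]

The right one is given by $\pi_!$ and by the counit $\pi_!\omega\to\omega$. The counit is a morphism of sections by Lemma \ref{discrete}: by adjunction, the relevant mapping spaces are $H^0(S_\varphi,\QQ)$, and both composites are the function $1$. This morphism induces an equivalence on $\Hom$, again by adjunction.

For the left one, we must show that the trace maps $\pi_!\one\to\one$, which are adjoint to the fundamental classes of the $S_\gamma$, form a morphism of cosections. Both diagrams are monoidal, so it is enough to consider a morphism $\varphi:\gamma\to\delta$. Let $\ov q:\ov S_\varphi\to\ov S_\delta$ be its forward map, and put
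\[T:=\ov S_\varphi\times_{\ov S_\delta}S_\delta.\]
This stack is flat of relative dimension zero over the smooth stack $\ov S_\varphi$, so it has pure dimension $e=\dim\ov S_\varphi$. Base change gives
\[\Map(\pi_!\one,\ov q_*\one)\simeq\Map(\one,\omega_T\tw{-e}).\]
The object $\omega_T\tw{-e}$ lies in degrees $\geq0$. So this space is discrete, and it injects into the top Borel--Moore homology of $T$.

The two composites which must agree are the fundamental cycle $[T]$ and the cycle $\nu_*[S_\varphi]$, where $\nu:S_\varphi\to T$ is the natural map. Their equality is the geometric content of the splitting axiom in \cite{Be}, and we recall the reason. Up to a smooth factor, $\nu$ is the map
\[\Mpre_A\lra\Mbar_A\times_{\Mbar_B}\Mpre_B.\]
A point of the target is a prestable curve together with a labelled set of nodes of its stabilization, indexed by $E(u)$. Over each labelled node lies a chain of nodes of the prestable curve, with smoothing parameters $t_1,\dots,t_s$. The smoothing parameter of the labelled node pulls back to $t_1\cdots t_s$, up to a unit. So $T$ is smooth-locally a product of normal crossing divisors $\{t_1\cdots t_s=0\}$ and a smooth factor. In particular it is reduced. A lift to $\Mpre_A$ is the choice of one node in each chain, that is, of one branch of each divisor. Hence $\nu$ is the normalization of $T$, and $\nu_*[S_\varphi]=[T]$.

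Lemma \ref{discrete} now gives the left morphism, and we conclude by Lemma \ref{hom}.
\end{proof}

\subsection{The virtual pullback}
We recall the deformation to the normal bundle, from \cite[Section 1]{Kh} and \cite{HKR}. For a map $f:M\to S$ of derived stacks, let $\mathrm{Def}(f)\to\Aff$ be the derived stack whose points over $Z\to\Aff$ are pairs consisting of a map $Z\to S$ and a lift to $M$ of its restriction to the derived zero fibre $Z_0$. Over $\Gm$ it is $S\times\Gm$. If $f$ is representable and quasi-smooth of virtual relative dimension $r$, then $\mathrm{Def}(f)$ is algebraic, and its zero fibre is a vector bundle stack $\rho:N\to M$ of relative dimension $-r$. The virtual pullback $f^!$ is specialization from $S$ to $N$, followed by the inverse of $\rho^*$.

The definition shows that $\mathrm{Def}$ preserves finite limits, as a functor from arrows to stacks over $\Aff$. Applying it to Lemma \ref{cartesian}, we obtain diagrams on $\TT$ and maps of diagrams
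\[S\xleftarrow{\ \mathrm{pr}\ }S\times\Gm\xrightarrow{\ j\ }\mathrm{Def}\xleftarrow{\ i\ }N\xrightarrow{\ \rho\ }M.\]
The lax monoidal structures on $\mathrm{Def}$ and $S\times\Gm$ are given by restriction to the fibre product over $\Aff$. By Lemma \ref{cartesian}, the forward maps of all five diagrams are base changes of those of $S$. So they are finite, and $\mathrm{pr}^*$, $j^*$, $i^*$ and $\rho^*$ are transformations of families.

For a morphism $\varphi:\gamma\to\delta$, the backward map
\[\mathrm{Def}(M_\gamma\to S_\varphi)\lra\mathrm{Def}(M_\gamma\to S_\gamma)\]
is smooth of relative dimension $m|E(v)|$. Indeed, its fibres parametrize maps $Z\to X^{E(v)}$ with prescribed restriction to $Z_0$, and $Z_0$ is cut out by one equation. So its relative tangent complex is the pullback of the tangent bundle of $X^{E(v)}$. It follows that $k$ is a grading of $N$. By \eqref{rank} and (H2),
\[\omega_N\tw{-k}\simeq\rho^*\omega_M\tw{-c_1}.\]
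This is an equivalence of sections, by the uniqueness in Lemma \ref{discrete}. For the same reason, the four pullback functors preserve the cosections $\one$.

\begin{prop}\label{virtual}
The virtual pullbacks lift to a monoidal natural transformation of functors on $\TT$
\[f^!:\CBM(S)\tw{-k}\lra\CBM(M)\tw{-c_1}.\]
\end{prop}

\begin{proof}
Let $b=\omega_S\tw{-k}$. Since $\Log$ is a commutative algebra, $b\boxtimes\Log$ is a section over $S\times\Gm$, and the unit gives a morphism of sections $\mathrm{pr}^*b\to b\boxtimes\Log$. By Lemma \ref{adjoint}, $j_*(b\boxtimes\Log)$ is a section over $\mathrm{Def}$. Hence $\Psi(b)$ is a section over $N$. Its structure maps are the usual K\"unneth and base change maps for nearby cycles.

We claim that $\mathrm{sp}:\Psi(b)\to\omega_N\tw{-k}$ is a morphism of sections. Let $\varphi:\gamma_1\sqcup\cdots\sqcup\gamma_n\to\delta$, with correspondence
\[N_{\gamma_1}\times\cdots\times N_{\gamma_n}\xleftarrow{\ p\ }N_\varphi\xrightarrow{\ q\ }N_\delta.\]
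Adjunction, duality and the grading condition give
\[\Map\big(\varphi(\Psi(b)),\,\omega_{N_\delta}\tw{-k}\big)\simeq
\Map\big(\one,\ p^*(\mathbb{D}\Psi(\omega_{S_{\gamma_1}})\boxtimes\cdots\boxtimes\mathbb{D}\Psi(\omega_{S_{\gamma_n}}))\big).\]
The object on the right is constructible and lies in degrees $\geq0$. So this space is discrete. An element of it is determined by a locally constant function on a product of Milnor fibres, for each point of a smooth chart of $N_\varphi$.

We have two elements to compare. The first applies $\mathrm{sp}$ to each factor and then the structure map of $\omega_N\tw{-k}$. It is the product of the functions $1$. The second applies the structure map of $\Psi(b)$ and then $\mathrm{sp}$. On the homology of Milnor fibres, that structure map is induced by three maps of spaces:
\begin{itemize}
\item the identification of a product of Milnor fibres with the Milnor fibre of the fibre product over $\Aff$;
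\item the homotopy equivalence of Milnor fibres given by the smooth backward map;
\item the map of Milnor fibres given by the finite forward map.
\end{itemize}
Each of these pulls the function $1$ back to the function $1$. So the two elements agree, and the claim follows from Lemma \ref{discrete}.

We now have morphisms of systems which, by Lemma \ref{hom}, induce monoidal natural transformations
\begin{align*}
\Hom_S(\one,b)&\lra\Hom_{S\times\Gm}(\one,b\boxtimes\Log)\xleftarrow{\ j^*\ }\Hom_{\mathrm{Def}}(\one,j_*(b\boxtimes\Log))\\
&\xrightarrow{\ i^*\ }\Hom_N(\one,\Psi(b))\xrightarrow{\ \mathrm{sp}\ }\Hom_N(\one,\omega_N\tw{-k})\xleftarrow{\ \rho^*\ }\Hom_M(\one,\omega_M\tw{-c_1}).
\end{align*}
The map $j^*$ is an equivalence by adjunction, and $\rho^*$ is an equivalence by (H2). Inverting them gives the required transformation. For each $\gamma$, it is specialization followed by the inverse of $\rho^*$.
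\end{proof}

\subsection{The chain-level theory and its formality}
Regard $\mathsf{B}$ as a discrete scheme. Addition has finite fibres, so $\mathsf{B}$ is a constant diagram, graded by $c_1$. The category $D(\mathsf{B})$ is monoidal under convolution.

Fix an ample class, and let $\mathsf{B}_d$ be the finite set of classes of degree at most $d$. Its complement is an ideal of $\mathsf{B}$. So restriction to the sets $\mathsf{B}_d$ is a tower of monoidal localizations of $D(\mathsf{B})$. By Lemma \ref{hom}, the commutative algebra $\CBM(\mathsf{B})\tw{-c_1}$ maps to the tower of commutative algebras
\[\Lambda_d=\bigoplus_{\beta\in\mathsf{B}_d}\QQ\tw{-c_1(\beta)}\,Q^\beta,\qquad Q^\beta Q^{\beta'}=Q^{\beta+\beta'}.\]
We call this tower $\Lambda$. Its terms are pure, and the limit of the underlying algebras is the graded Novikov ring of $X$, with $Q^\beta$ in degree $2c_1(\beta)$. Different ample classes give cofinal towers.

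\begin{theo}\label{lift}
For any projective manifold $X$ there is a canonical homotopy cohomological field theory $\Omega_X$ over $\Lambda$, with values in complexes of rational mixed Hodge structures, whose cohomology is the Gromov--Witten theory of $X$ in all genera.
\end{theo}

\begin{proof}
The total degree is a map of diagrams $\deg:M\to\mathsf{B}$, compatible with the gradings. It is proper, because stable maps of a given type and degree form a proper Deligne--Mumford stack and each class has finitely many decompositions. The backward maps of both diagrams are identities, so $\deg_!$ is a transformation of families.

As in the proof of Proposition \ref{BM}, the unit $\one\to\deg_!\one$ and the counit $\deg_!\omega\to\omega$ are controlled by the discrete spaces $H^0(M_\varphi,\QQ)$, where they give the function $1$. They therefore define a morphism of systems, and a monoidal natural transformation
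\[\deg_*:\CBM(M)\tw{-c_1}\lra\Lambda.\]
Combining it with \eqref{source} and Propositions \ref{stab} and \ref{virtual}, we define $\Omega_X$ as the composite
\[P(A)\otimes W_X(A')\xrightarrow{\ \pi^*\ }\CBM(S_\gamma)\tw{-k}\xrightarrow{\ f^!\ }\CBM(M_\gamma)\tw{-c_1}\xrightarrow{\ \deg_*\ }\Lambda.\]
This is an action in the sense of Definition \ref{action}. Every lift made along the way was unique up to a contractible choice.

To compute its cohomology, let $\gamma$ be the identity of a vertex of genus $g$ with $n$ legs. Take the classes in $H_*(\Mbar_{g,n})$ and $H_*(X)$ which are Poincar\'e dual to $\xi\in H^*(\Mbar_{g,n})$ and to $\alpha_1,\dots,\alpha_n\in H^*(X)$. The maps $\pi^*$ and $f^!$ commute with cap products, and $\pi^*[\ov S_\gamma]=[S_\gamma]$. Moreover $f^![S_\gamma]$ is the virtual class of the quasi-smooth stack $M_\gamma$, which is the class of Behrend and Fantechi (see \cite{Kh}, \cite{BF}). So the value of $\Omega_X$ on these classes is
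\[\sum_\beta Q^\beta\int_{[\Mbar_{g,n}(X,\beta)]^{\mathrm{vir}}}\mathrm{st}^*\xi\cdot\mathrm{ev}_1^*\alpha_1\cdots\mathrm{ev}_n^*\alpha_n,\]
where $\mathrm{st}$ is the map to $\Mbar_{g,n}$. These are the Gromov--Witten classes.
\end{proof}

The \textit{chain-level Gromov--Witten theory} of $X$ is $\rat(W_X,\Lambda,\Omega_X)$.

\begin{theo}\label{main}
There is an equivalence of modular operads $\theta:C_*(\Mbar;\QQ)\simeq H_*(\Mbar;\QQ)$, independent of $X$, with respect to which the chain-level Gromov--Witten theory of every projective manifold $X$ is formal.
\end{theo}

\begin{proof}
The equivalence $\theta$ was fixed in Section \ref{secHodge}, before choosing $X$. By Theorem \ref{lift}, the chain-level theory comes from a theory in $\Vv$. The objects $W_X(A)$ are pure because $X$ is smooth and projective. The objects $\Lambda_d$ are finite sums of the pure objects $\QQ\tw{k}$. So Proposition \ref{criterion} applies.
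\end{proof}

No purity is needed for the spaces of stable maps or for the deformation spaces. They enter only in the construction of a morphism whose source and target are pure.

\begin{coro}\label{unique}
Let $\Omega'$ be any action of $P$ on $W_X$ over $\Lambda$, in $\Vv$, whose cohomology is the Gromov--Witten theory of $X$. Then $\rat\,\Omega'$ is equivalent to the chain-level Gromov--Witten theory of $X$.
\end{coro}

\begin{proof}
By Proposition \ref{criterion}, both are equivalent to the same cohomological field theory, pulled back along the same $\theta$.
\end{proof}

Let $\mathbb{K}$ be the Novikov field of formal series $\sum a_it^{\lambda_i}$, with $a_i\in\QQ$ and real exponents $\lambda_i\to\infty$. Let $z$ be a variable of degree $2$. A K\"ahler form $\sigma$ on $X$ defines a map from the Novikov ring to $\mathbb{K}[z^{\pm1}]$, sending $Q^\beta$ to $t^{\sigma\cdot\beta}z^{c_1(\beta)}$.

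\begin{coro}\label{sympl}
Let $X$ and $X'$ be projective manifolds which are symplectomorphic for some K\"ahler forms. Then their chain-level Gromov--Witten theories over $\mathbb{K}[z^{\pm1}]$ are equivalent.
\end{coro}

\begin{proof}
Algebraic and symplectic Gromov--Witten classes agree \cite{LT}, \cite{Si}. So the two cohomological field theories over $\mathbb{K}[z^{\pm1}]$ are isomorphic. Now apply Theorem \ref{main} to $X$ and to $X'$.
\end{proof}

\begin{rema}
In genus zero, $\theta$ identifies the chains on $\Mbar_{0,\bullet+1}$ with the hypercommutative operad, and Theorem \ref{main} says that quantum cohomology carries no higher hypercommutative operations. By \cite{CH2}, the same is true of the Barannikov--Kontsevich algebra. Thus, over a common field of coefficients, a mirror isomorphism between the two hypercommutative algebras on cohomology lifts to the cochain level.
\end{rema}

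\begin{rema}
The proof works for the equivalence $\theta$ attached to any multiplicative splitting of the weight filtration. We make no claim for other formality equivalences of $C_*(\Mbar;\QQ)$. Nor do we claim that the $A_\infty$-algebra obtained by restricting the action to the real associahedra in $\Mbar_{0,\bullet+1}$ is formal. That restriction is not algebraic, and we have not shown that $\theta$ turns it into the standard map from the associative operad.
\end{rema}

\end{document}
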